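# The scaling hypothesis for Smoluchowski's coagulation equation with the Brownian kernel

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the dynamical scaling hypothesis for Smoluchowski's original kernel $(x^{1/3}+y^{1/3})(x^{-1/3}+y^{-1/3})$. There is exactly one self-similar profile of unit mass, and every solution of finite mass converges to it after rescaling. We also classify the fat-tailed scaling limits and their domains of attraction. For multicomponent kernels that are asymptotically Brownian along the mean composition, we prove localization on a ray and self-similarity along it. The main tool is a new functional that is nonincreasing along pairs of solutions.

## 1. Introduction

Smoluchowski's equation for a size distribution $f_t$, a nonnegative measure on $(0,\infty)$, is

$$\frac d{dt}\int\varphi\,df_t=\frac12\iint K(x,y)\,\Delta\varphi(x,y)\,f_t(dx)f_t(dy),\qquad \Delta\varphi(x,y)=\varphi(x+y)-\varphi(x)-\varphi(y).\tag{1}$$

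Smoluchowski [16] derived it in 1916 for spheres in Brownian motion, with the kernel

$$K(x,y)=(x^a+y^a)(x^{-a}+y^{-a}),\qquad a=\tfrac13 .\tag{2}$$

Throughout, $K$ is this kernel and $a=1/3$. The *scaling hypothesis* asserts that $t^2f(t,tx)$ converges to a profile that depends on the initial datum only through its mass. In aerosol science this profile is the self-preserving distribution of Friedlander and Wang [9].

### Previous results

- **Solvable kernels.** Menon and Pego [12] found all scaling limits and their domains of attraction for the kernels $2$, $x+y$ and $xy$. As Franco and Kepka [8] point out, this has been done for no other kernel.
- **Existence.** Finite-mass profiles exist for large classes of kernels [5, 7]. Fat-tailed profiles for (2) were constructed in [13].
- **Uniqueness.** Profiles are unique for sufficiently small perturbations of the constant kernel [14, 17, 18], for the kernels $(xy)^{-\lambda}$ [10], and for the diagonal kernel [11]. Partial results are in [3].
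- **Convergence.** Cañizo and Throm [4] proved the scaling hypothesis for small bounded perturbations of the constant kernel.
- **Several components.** Ferreira, Lukkarinen, Nota and Velázquez [6] proved that mass localizes on a ray for a broad class of non-gelling kernels. Self-similarity along the ray is known when the kernel on the ray is solvable: constant in [6], multiplicative in [8].

For the kernel (2), both convergence and uniqueness of the profile have remained open; see the introduction of [18]. We prove both.

### Setting

For a measure $f$ and $q>0$, put $e_q(x)=1-e^{-qx}$ and

$$M_\alpha=\int x^\alpha df,\qquad B_\alpha(q)=\int x^\alpha e_q\,df,\qquad B=B_0,\qquad J=B^2+B_aB_{-a}.$$

We write $M_\alpha(f)$ and $B_\alpha[f]$ to show the measure, and $B_\alpha(t,q)=B_\alpha[f_t](q)$. Primes denote derivatives in $q$.

Since $\Delta e_q(x,y)=-e_q(x)e_q(y)$, equation (1) with $\varphi=e_q$ reads

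$$B(t_0,q)-B(t_1,q)=\int_{t_0}^{t_1}J(t,q)\,dt\qquad(0<t_0<t_1,\ q>0).\tag{3}$$

A **solution** is a measurable family $(f_t)_{t>0}$ of nonzero measures with $\int\min(x,1)\,df_t<\infty$ that satisfies (3). This includes the usual weak solutions, continuous or discrete. The **trace** of a solution is $b(q)=\lim_{t\downarrow0}B(t,q)$. The solution has **initial datum** $f_0$ if $b=B[f_0]<\infty$.

Let $D_sf$ be the image of $f$ under $x\mapsto x/s$. If $f_t$ has density $f(t,x)$, then $tD_sf_t$ has density $ts\,f(t,sx)$.

We write $\mu_n\Rightarrow\mu$ if $\int(1+x^a)\,d\mu<\infty$ and $\int\varphi\,d\mu_n\to\int\varphi\,d\mu$ for every continuous $\varphi$ on $(0,\infty)$ with $|\varphi|\le C(1+x^a)$.

### Results

**Theorem 1 (scaling hypothesis).** There is exactly one measure $\Phi_1$ with $M_1(\Phi_1)=1$ such that $t^{-1}D_{1/t}\Phi_1$ is a solution. It has a density. Every solution whose initial datum has mass $m=M_1(f_0)\in(0,\infty)$ satisfies

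$$\lim_{t\to\infty}\ t\int\varphi\Big(\frac{x}{mt}\Big)f_t(dx)=\int\varphi\,d\Phi_1$$

for every continuous $\varphi$ with $|\varphi(x)|\le C(x^{-N}+x)$ for some $C,N\geq 0$. If also $M_{3/2}(f_0)<\infty$, then with $\varepsilon=1/50$,

$$\int_0^\infty\big|B[tD_{mt}f_t](q)-B[\Phi_1](q)\big|^2\frac{dq}{q^{3+\varepsilon}}\le Ct^{-\varepsilon}\qquad(t\ge1).$$

In particular, the number of particles is asymptotic to $M_0(\Phi_1)/t$, with a universal constant. The theorem covers Smoluchowski's original monodisperse problem.

**Theorem 2 (all scaling limits).** For each $\rho\in(1/3,1]$ there is exactly one solution with trace $q^\rho$. It has the form $t^{-1}D_{t^{-1/\rho}}\Phi_\rho$. Let $f$ be a solution with initial datum $f_0$, and put $U(x)=\int_{(0,x]}y\,f_0(dy)$.

1. Suppose $U$ is regularly varying at infinity with index $1-\rho$, where $\rho\in(1/3,1]$. Define $s(t)$ for large $t$ by $t\,b(1/s(t))=1$. Then $tD_{s(t)}f_t\Rightarrow\Phi_\rho$.
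2. Conversely, suppose $tD_{s(t)}f_t\Rightarrow\Phi\ne0$ for some positive function $s$. Then there is $\rho\in(1/3,1]$ such that $U$ is regularly varying with index $1-\rho$ and $\Phi=D_c\Phi_\rho$ for some $c>0$.

For several components, let $E=[0,\infty)^d\setminus\{0\}$ and $|z|=\sum_i z_i$. Consider (1) on $E$ with the kernel

$$\mathcal K(z,w)=k(z,w)\,K(|z|,|w|),\qquad 0<k_0\le k\le 1/k_0,$$

where $k$ is symmetric and Borel.

**Theorem 3 (localization and universality).** Let $(\mu_t)_{t\ge0}$ be finite measures on $E$ that solve this equation for all bounded Borel $\varphi$, with $\int_0^T\iint\mathcal K\,d\mu_td\mu_t\,dt<\infty$ for all $T$. Put $\omega=\int z\,d\mu_0$. Suppose that $|\omega|=1$ and that, for all $x,y>0$,

$$k(\lambda z,\lambda w)\to1\quad\text{as }(\lambda,z,w)\to(\infty,x\omega,y\omega).$$

Then for every continuous $\varphi$ on $E$ with $|\varphi|\le C(1+|z|)$,

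$$\lim_{t\to\infty}\ t\int\varphi(z/t)\,\mu_t(dz)=\int\varphi(x\omega)\,\Phi_1(dx).$$

The condition $|\omega|=1$ is a normalization. One example is $\mathcal K=(r(z)+r(w))(1/r(z)+1/r(w))$, where the radius $r$ is any positive continuous function homogeneous of degree $1/3$. Another, with $d=1$, is the slip-corrected kernel $(x^a+y^a)(c(x)x^{-a}+c(y)y^{-a})$, where $c$ lies between positive constants and $c(x)\to1$ at infinity.

All these kernels are non-gelling, and we make no claim about non-solvable gelling kernels. The rate in Theorem 1 is not expected to be sharp.

### Method

For $\sigma$ slightly larger than $4/3$, consider

$$\mathcal E(f,g)=\int_0^\infty\frac{(B[f]-B[g])^2}{B_a[f]+B_a[g]}\,\frac{dq}{q^{1+\sigma}}.\tag{4}$$

We show that $\mathcal E$ is nonincreasing along two solutions with matching tails. They need not be close to each other or to a profile. Since $B_\alpha[\lambda D_sf](q)=\lambda s^{-\alpha}B_\alpha[f](q/s)$,

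$$\mathcal E(\lambda D_sf,\lambda D_sg)=\lambda s^{a-\sigma}\,\mathcal E(f,g).\tag{5}$$

Because $\sigma>1+a$, monotonicity becomes decay in self-similar variables.

The transform $B$ and the use of regular variation come from [12]. Contraction in Laplace-based norms was proved for the solvable kernels in [2], and Laplace representations of non-constant kernels were used perturbatively in [14]. The localization step in Section 7 follows the method of [6]. The new ingredients are the functional (4) and Lemma 8.

## 2. A priori estimates

Call $f$ *admissible* if $f\ne0$ and $M_0+M_a<\infty$. Put $c_\kappa=\kappa/\Gamma(1-\kappa)$ for $0<\kappa<1$. The identities $x^\kappa=c_\kappa\int_0^\infty e_p(x)p^{-1-\kappa}dp$ and $x^{-a}=\Gamma(a)^{-1}\int_0^\infty e^{-px}p^{a-1}dp$ give

$$M_\kappa=c_\kappa\int_0^\infty B(p)\,p^{-1-\kappa}dp,\tag{6}$$

$$B_a(q)=c_a\int_0^\infty\big(B(p)+B(q)-B(p+q)\big)p^{-1-a}dp,\tag{7}$$

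$$B_{-a}(q)=\frac1{\Gamma(a)}\int_0^\infty\big(B(p+q)-B(p)\big)p^{a-1}dp.\tag{8}$$

From $K=(x^a+y^a)^2/(xy)^a$ we also have

$$K\min(x,y)^a\le2(x^a+y^a),\qquad 4\le K\le(x^a+x^{-a})(y^a+y^{-a}).\tag{9}$$

**Lemma 4.** Let $f$ be admissible.

(a) For $\alpha\in\{-a,0,a\}$, the function $B_\alpha$ is positive, smooth, increasing and concave, with $B_\alpha(0+)=0$. Moreover
$$B_{-a}\le q^aM_0,\qquad B^2\le B_aB_{-a},\qquad 2B^2\le J\le2B_aB_{-a},\qquad0\le qJ'\le2J.$$

(b) $B_{-a}/B$ and $B_{-a}/B_a$ are nondecreasing, and $B_{-a}/(qB_a)$ is nonincreasing.

(c) If $\kappa>a$ and $B(p)\le Ap^\kappa$ for $p\le q$, then $B_a(q)\le C_\kappa Aq^{\kappa-a}$. If $0\le\kappa<1-a$ and $B(p)\le Ap^\kappa$ for all $p$, then $B_{-a}(q)\le C_\kappa Aq^{\kappa+a}$.

*Proof.* (a) Use $e_q(x)\le(qx)^a$, the Cauchy–Schwarz inequality, and $0\le qB_\alpha'\le B_\alpha$.

(b) The quantity $qB_\alpha'/B_\alpha$ is the mean of the decreasing function $x\mapsto qx/(e^{qx}-1)$ under the probability measure proportional to $x^\alpha e_qf$. By Chebyshev's covariance inequality it is nonincreasing in $\alpha$. It also lies in $[0,1]$. The three claims follow.

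(c) By monotonicity and concavity of $B$, the bracket in (7) is at most $\min(B(p),B(q))$, and the bracket in (8) is at most $\min(B(q),qB(p)/p)$. Split both integrals at $p=q$. ∎

**Lemma 5.** Let $f$ be a solution and $t>0$.

(a) $B(t,q)\le M_0(f_t)\le1/(2t)$. Each $f_t$ is admissible, and $M_a(f_t)$ is nonincreasing. Equation (1) holds in integrated form on $(0,\infty)$ for bounded Borel $\varphi$, for $\varphi=x^ae_q$, and for $\varphi=x^a$.

(b) $f_t((0,\delta])\le t^{-1}\exp\big(-\tfrac14tM_a(f_t)\delta^{-a}\big)$ for all $\delta>0$. In particular, all negative moments are locally bounded in $t>0$.

(c) $-\partial_tB_a\le2BB_a$. In particular, $tB_a(t,q)$ is nondecreasing in $t$.

(d) If the trace $b$ is finite, then $B(t,q)/b(q)\to1$ as $q\to0$. In particular, finite mass is conserved.

*Proof.* (a) By (3) and Cauchy–Schwarz, $\partial_t(1/B)=J/B^2\ge2$. Hence $B\le1/(2t)$. Letting $q\to\infty$ gives the bound on $M_0$ and
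$$\int_{t_0}^{t_1}\iint K\,df_tdf_t\,dt<\infty.$$
Thus $M_a(f_t)$ is finite for almost every $t$. By (6) it is nonincreasing, so it is finite for every $t>0$.

Both sides of the integrated form of (1) are now integrals of $\varphi$ against finite signed measures. They agree for all $e_q$, and hence for $\varphi=1$. By uniqueness of Laplace transforms they agree for all bounded Borel $\varphi$.

Next let $\varphi_R=\min(x^a,R)e_q$. For $x\le y$ we have $0\le\varphi_R(x)\le x^a$ and
$$0\le\varphi_R(x+y)-\varphi_R(y)\le x^a+y^ae^{-qy}(qx)^a\le2x^a.$$
By (9), $K|\Delta\varphi_R|\le4(x^a+y^a)$. Dominated convergence lets us send $R\to\infty$, and then $q\to\infty$.

(b) For $\varphi=1_{(0,\delta]}$ we have $\Delta\varphi\le-\frac12(\varphi(x)+\varphi(y))$. Since $K\ge(y/x)^a$,
$$\frac d{dt}f_t((0,\delta])\le-\tfrac12\delta^{-a}M_a(f_t)\,f_t((0,\delta]).$$
Integrate from $t/2$ to $t$ and use (a).

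(c) Write $e=e_q$. Using $e(x+y)=e(x)+e(y)-e(x)e(y)$ and $0\le e\le1$,
$$\begin{aligned}-\Delta(x^ae)&=(x+y)^ae(x)e(y)-\big((x+y)^a-x^a\big)e(x)-\big((x+y)^a-y^a\big)e(y)\\&\le\big(x^a+y^a-(x+y)^a\big)e(x)e(y)\le\min(x,y)^ae(x)e(y).\end{aligned}$$
By (1), (9) and (a), $-\partial_tB_a\le2BB_a\le B_a/t$.

(d) We have $\log\big(b(q)/B(t,q)\big)=\int_0^t(J/B)(r,q)\,dr$. For $q\le1$, Lemma 4 gives
$$\frac JB(r,q)\le2B_a(r,q)\frac{B_{-a}(r,1)}{B(r,1)}\le2\frac JB(r,1).$$
The middle term tends to $0$ with $q$, and the last is integrable on $(0,t)$. Dominated convergence proves the claim. Mass conservation follows from $M_1=\lim_{q\to0}B/q$. ∎

By (a), $J$ is continuous and $B$ is $C^1$ in $(t,q)\in(0,\infty)^2$.

**Lemma 6.** Let $a<\rho\le1$, $0<\theta\le\rho$ and $\theta<1-a$. Suppose the trace of a solution satisfies $b(q)\le Aq^\rho$ for $q\le1$. Then for $t>0$ and $q\le1$,
$$B_{-a}(t,q)\le C(1+t^{\theta-1})q^{\theta+a},\qquad J(t,q)\le C(1+t^{\theta-1})q^{\rho+\theta},$$
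where $C=C(A,\rho,\theta)$.

*Proof.* For $p\le1$ we have $B(t,p)\le Ap^\rho\le Ap^\theta$. For $p\ge1$, concavity and Lemma 5(a) give
$$B(t,p)\le\min\big(Ap,1/(2t)\big)\le(Ap)^\theta(2t)^{\theta-1}.$$
Lemma 4(c) gives the bound on $B_{-a}$, and also $B_a\le Cq^{\rho-a}$ for $q\le1$. Finally, $J\le2B_aB_{-a}$. ∎

**Lemma 7 (compactness).** Let $\rho\in(a,1]$. Let $f^n$ be solutions whose traces satisfy $b_n(q)\le Aq^\rho$ for $q\le1$ and converge pointwise to $b\not\equiv0$. Then there is a solution $f$ with trace $b$ such that, along a subsequence, $f_t^n\Rightarrow f_t$ for all $t>0$.

*Proof.* Lemma 6 with $\theta=a$, together with $qJ'\le2J$, gives
$$J^n(t,q)\le C(1+q^2)(1+t^{a-1}).$$
Also $0\le\partial_qB^n\le b_n(q)/q$. By Arzelà–Ascoli, a subsequence of $B^n$ converges locally uniformly on $[0,\infty)\times(0,\infty)$ to a function $B$ with $B(0,\cdot)=b$.

Fix $t>0$ and $\kappa\in(a,\rho)$. By Lemma 5(a) and (6), $M_0(f_t^n)$ and $M_\kappa(f_t^n)$ are bounded. The functions $x^a$ and $x^\alpha e_q$, $\alpha\in\{-a,0,a\}$, vanish at $0$ and are $o(x^\kappa)$ at infinity. Their integrals therefore pass to any vague limit of $f_t^n$. Every such limit has transform $B(t,\cdot)$, so there is only one, which we call $f_t$.

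It follows that $J^n\to J$ pointwise, and (3) passes to the limit by dominated convergence. We have $f_t\ne0$ for small $t$ because $b\not\equiv0$, and then for all $t$ because $tB_a$ is nondecreasing. Finally, $M_a(f_t^n)\to M_a(f_t)>0$, so Lemma 5(b) gives tightness at $0$. ∎

**Existence of solutions.** We use a result of Norris [15, Theorem 2.1]. Suppose $K(x,y)\le\psi(x)\psi(y)$, where $\psi>0$ is continuous and both $\psi$ and $\psi^2$ are sublinear. (Sublinear means $\psi(\lambda x)\le\lambda\psi(x)$ for $\lambda\ge1$.) Then every datum with $\int(\psi+\psi^2)\,df_0<\infty$ has a global solution of (1), and $\int\psi\,df_t\le\int\psi\,df_0$.

By (9) this applies with $\psi=x^a+x^{-a}$ to nonzero finite data with compact support in $(0,\infty)$. These solutions stay nonzero, since the loss rate at size $x$ is at most $C\psi(x)$. Restricting a datum to $[1/n,n]$ and applying Lemma 7 gives a solution for every nonzero datum with $b(q)=O(q^\rho)$ at $0$ for some $\rho>a$. This covers all data in Theorems 1 and 2(1).

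## 3. A weighted positivity lemma

For $r>1$ put $j(r)=(r-1)^{-1-a}-r^{-1-a}>0$, and define
$$TG(q)=\int_0^1G(rq)\,r^{-1-a}dr+\frac1aG(q)+\int_1^\infty\big(G(q)-G(rq)\big)j(r)\,dr.$$
For an admissible measure, (7) can be written as
$$B_a(q)=c_aq^{-a}\Big[\int_0^\infty B(rq)r^{-1-a}dr+\int_1^\infty\big(B(q)-B(rq)\big)(r-1)^{-1-a}dr\Big].$$
Inserting $(r-1)^{-1-a}=j(r)+r^{-1-a}$ gives the first of the identities

$$B_a=c_aq^{-a}\,TB,\qquad B=c_aq^{-a}\,TB_{-a}.\tag{10}$$

The second is the first applied to $x^{-a}f$, and holds when $M_{-a}<\infty$.

**Lemma 8.** Let $\frac56<\zeta\le\frac56+\frac1{100}$. Let $h>0$ be nondecreasing on $(0,\infty)$, with $h(q)/q$ nonincreasing. Put
$$\langle G,H\rangle_h=\int_0^\infty G(q)H(q)\,h(q)\,q^{-1-2\zeta}dq,\qquad\|G\|_h^2=\langle G,G\rangle_h .$$
If $G\in C^1(0,\infty)$ and $\|G\|_h+\|qG'\|_h<\infty$, then
$$\|TG\|_h\le C_\zeta\big(\|G\|_h+\|qG'\|_h\big)\qquad\text{and}\qquad\langle G,TG\rangle_h\ge0 .$$

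*Proof.* We drop the subscript $h$ and write $G_r(q)=G(rq)$. Then
$$\|G_r\|^2=r^{2\zeta}\int_0^\infty G(q)^2\,h(q/r)\,q^{-1-2\zeta}dq.$$
The two monotonicity assumptions give

$$\|G_r\|\le r^\zeta\|G\|\quad(r\ge1),\qquad\|G_r\|\le r^{\zeta-1/2}\|G\|\quad(r\le1).\tag{11}$$

Write $TG=H+Z$, where $H$ is the first integral in the definition of $T$.

*The term $H$.* Since $\zeta-\frac12>a$, Minkowski's inequality and (11) give $\|H\|\le C\|G\|$. The same argument applied to $|G|$ shows that
$$I(q)=\int_0^qG(p)p^{-1-a}dp$$
converges absolutely. We have $H=q^aI$ and $G=q^{1+a}I'$.

The function $v(q)=h(q)q^{2a-2\zeta}$ is nonincreasing, because $2\zeta-2a>1$. Integration by parts gives
$$\int_\delta^RGH\,h\,q^{-1-2\zeta}dq=\int_\delta^Rv\,II'\,dq\ge-\tfrac12v(\delta)I(\delta)^2 .$$
Since $\int_0^\infty vI^2\,dq/q=\|H\|^2<\infty$, the right side tends to $0$ along some sequence $\delta\to0$. Hence $\langle G,H\rangle\ge0$.

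*The term $Z$.* Put $\Lambda(\zeta)=\int_1^\infty(r^\zeta-1)j(r)\,dr$. We claim that $\Lambda(\zeta)<3=1/a$.

By the mean value theorem, $j_0(r):=j(r)-(1+a)r^{-2-a}\ge0$. Direct integration gives
$$(1+a)\int_1^\infty(r^\zeta-1)r^{-2-a}dr=\frac\zeta{1+a-\zeta},\qquad\int_1^\infty(r-1)j(r)\,dr=\frac1a+\frac1{1-a}.$$
The first formula also holds at $\zeta=1$, so $\int_1^\infty(r-1)j_0(r)\,dr=1/(1-a)$. Using $r^\zeta-1\le\zeta(r-1)$ and $\zeta\le253/300$, we get
$$\Lambda(\zeta)\le\frac\zeta{1+a-\zeta}+\frac\zeta{1-a}\le\frac{253}{147}+\frac{253}{200}<1.722+1.265<3 .$$

For $r\geq1$, (11) gives
$$\|G_r-G\|\le\int_1^r\|(qG')_u\|\,\frac{du}u\le\frac{r^\zeta-1}{\zeta}\,\|qG'\|.$$
So the integral defining $Z$ converges in norm, and $\|Z\|\le C(\|G\|+\|qG'\|)$. By Cauchy–Schwarz and (11),
$$\langle G,G-G_r\rangle\ge-(r^\zeta-1)\|G\|^2.$$
Therefore $\langle G,Z\rangle\ge(1/a-\Lambda(\zeta))\|G\|^2\ge0$. ∎

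## 4. The contraction

**Proposition 9.** Let $a<\theta\le\rho\le1$ and $\theta<1-a$. Let
$$\tfrac43<\sigma\le\tfrac43+\tfrac1{50},\qquad\sigma<3\theta+a .$$
Let $f$ and $g$ be solutions whose traces are $C^1$, vanish at $0+$, and each satisfy

$$|b'(q)-\rho q^{\rho-1}|\le Aq^{\rho+\theta-1}\qquad(0<q\le1).\tag{12}$$

Then $\mathcal E(f_t,g_t)$ is finite and nonincreasing on $(0,\infty)$. Moreover $\mathcal E(f_1,g_1)\le C(A,\rho,\theta,\sigma)$.

*Proof.* Put
$$F_\alpha=B_\alpha[f_t]-B_\alpha[g_t],\qquad S_\alpha=B_\alpha[f_t+g_t],\qquad F=F_0,\qquad h=\frac{S_{-a}}{S_a},\qquad\zeta=\frac{\sigma+a}2 .$$
The number $\zeta$ lies in the range of Lemma 8. By Lemma 4(b), applied to $f_t+g_t$, the weight $h$ satisfies the hypotheses of Lemma 8 at every time. So does the weight $1$.

*Step 1: a pointwise inequality.* Subtracting the two equations (3) gives
$$\partial_tF=-S_0F-\tfrac12S_{-a}F_a-\tfrac12S_aF_{-a}.$$
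Lemma 5(c) gives $-\partial_tS_a\le2S_0S_a$. Hence

$$\partial_t\frac{F^2}{S_a}=-\frac{2S_0F^2}{S_a}-hFF_a-FF_{-a}-\frac{F^2\,\partial_tS_a}{S_a^2}\le-hFF_a-F_{-a}F.\tag{13}$$

By (10), $F_a=c_aq^{-a}TF$ and $F=c_aq^{-a}TF_{-a}$. Both terms on the right of (13) are thus of the form treated in Lemma 8.

*Step 2: integrability.* Fix $0<t_0\le t_1$. In this step $t\in[t_0,t_1]$, and constants depend only on $t_0,t_1,A,\rho,\theta,\sigma$.

For each of the two solutions, $B(t,q)=b(q)-\int_0^tJ$. By (12), Lemma 6 and $0\le qJ'\le2J$,
$$|B-q^\rho|+|qB'-\rho q^\rho|\le Cq^{\rho+\theta}\qquad(q\le1).$$
So there is $q_0\in(0,1]$ such that, for $q\le q_0$,
$$B\ge\tfrac12q^\rho,\qquad B_a\ge B^2/B_{-a}\ge c\,q^{2\rho-\theta-a}.$$
For $q\ge q_0$ we have $B_a\ge c$ and $B+qB'\le1/t_0$. Therefore

$$\frac{F^2+(qF')^2}{S_a}\le C\min(q^{3\theta+a},1).\tag{14}$$

Since $0<\sigma<3\theta+a$, this bounds $\mathcal E(f_t,g_t)$, and gives the stated bound at $t=1$. Lemma 4(a) gives $hq^{-a}\le1/(t_0S_a)$. So (14) also yields
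$$\|F\|_h+\|qF'\|_h\le C.$$

Next put $\kappa=\min(1,\rho+\theta)$, so that $\kappa>2a=1-a$. We have $|F'(p)|\le C\min(p^{\kappa-1},p^{-1})$, and this bound is nonincreasing in $p$. The differentiated form of (8) gives
$$|F_{-a}'(q)|\le\frac1{\Gamma(a)}\int_0^\infty|F'(p+q)|\,p^{a-1}dp\le C\int_0^\infty\min(p^{\kappa-1},p^{-1})\,p^{a-1}dp<\infty .$$
By Lemma 5(b), $F_{-a}$ and $qF_{-a}'$ are also bounded. Thus $|F_{-a}|+|qF_{-a}'|\le C\min(q,1)$. As $0<\zeta<1$, we obtain, for the weight $1$,
$$\|F_{-a}\|_1+\|qF_{-a}'\|_1\le C.$$

*Step 3: conclusion.* Integrate (13) over $[t_0,t_1]$ and then against $q^{-1-\sigma}dq$. Step 2 and the norm bound in Lemma 8 justify Fubini's theorem. By the positivity in Lemma 8,
$$\mathcal E(f_{t_1},g_{t_1})-\mathcal E(f_{t_0},g_{t_0})\le-c_a\int_{t_0}^{t_1}\Big(\langle F,TF\rangle_h+\langle F_{-a},TF_{-a}\rangle_1\Big)dt\le0 .\qquad∎$$

## 5. Uniqueness and convergence

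If $f$ is a solution with trace $b$ and $\lambda,s>0$, then $(\lambda D_sf_{\lambda t})_{t>0}$ is a solution with trace $\lambda b(q/s)$.

**Proposition 10.** For each $\rho\in(a,1]$ there is exactly one solution with trace $q^\rho$. It equals $t^{-1}D_{t^{-1/\rho}}\Phi_\rho$ for a measure $\Phi_\rho$ that has a density.

*Proof. Existence.* For $\rho=1$, take the initial data $n\delta_{1/n}$. For $\rho<1$, take $c_\rho x^{-1-\rho}1_{[1/n,n]}\,dx$. In both cases $b_n\le q^\rho$ and $b_n\to q^\rho$, so Lemma 7 applies.

*Uniqueness.* Take $\theta=\min(\rho,1/2)$. Since $3\theta+a>4/3$, we can choose $\sigma$ as in Proposition 9. Let $f$ and $g$ have trace $q^\rho$. For $\lambda>0$ and $s=\lambda^{1/\rho}$, the rescaled solutions also have trace $q^\rho$. Proposition 9 and (5) give
$$\lambda^{1-(\sigma-a)/\rho}\,\mathcal E(f_\lambda,g_\lambda)=\mathcal E(\lambda D_sf_\lambda,\lambda D_sg_\lambda)\le C,$$
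with $C$ independent of $\lambda$. By monotonicity, for $\lambda<t$,
$$\mathcal E(f_t,g_t)\le\mathcal E(f_\lambda,g_\lambda)\le C\lambda^{(\sigma-a)/\rho-1}.$$
The exponent is positive, since $\sigma-a>1\ge\rho$. Letting $\lambda\to0$ gives $B[f_t]=B[g_t]$, so $f_t=g_t$.

*Self-similarity.* Uniqueness gives $\lambda D_{\lambda^{1/\rho}}f_\lambda=f_1=:\Phi_\rho$ for all $\lambda>0$. For $\varphi\in C_c^1(0,\infty)$, equation (1) then becomes
$$\rho^{-1}\int x\,\partial_x\varphi\,d\Phi_\rho=\int\varphi\,d\Phi_\rho+\frac12\iint K\Delta\varphi\,d\Phi_\rho d\Phi_\rho .$$
The right side is bounded by $C\|\varphi\|_\infty$. So $x\Phi_\rho$ is a function of bounded variation. ∎

Combining Lemma 7 with uniqueness gives the following.

**Corollary 11.** Let $\rho,\rho'\in(a,1]$. If solutions $f^n$ have traces $b_n\to q^\rho$ pointwise, with $b_n(q)\le Aq^{\rho'}$ for $q\le1$, then $f_1^n\Rightarrow\Phi_\rho$.

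### Proof of Theorem 1

The trace of $t^{-1}D_{1/t}\Phi$ is $\lim_{t\to0}B[\Phi](tq)/t=M_1(\Phi)\,q$. So existence and uniqueness of $\Phi_1$ follow from Proposition 10.

Replacing $f_t$ by $D_mf_t$, we may assume $m=1$. The solutions $\lambda D_\lambda f_{\lambda t}$ have traces $\lambda b(q/\lambda)\le q$, which tend to $q$ as $\lambda\to\infty$. Corollary 11 gives $\lambda D_\lambda f_\lambda\Rightarrow\Phi_1$.

All these measures and $\Phi_1$ have mass $1$, so the convergence extends to test functions of linear growth. Lemma 5(b), applied to the rescaled solutions, extends it to test functions bounded by $Cx^{-N}$ near $0$.

If $M_{3/2}(f_0)<\infty$, then $0\le1-b'(q)\le M_{3/2}(f_0)\,q^{1/2}$. Apply Proposition 9 with $\rho=1$, $\theta=\frac12$, $\sigma=\frac43+\varepsilon$ and $g_t=t^{-1}D_{1/t}\Phi_1$. By (5), for $t\ge1$,
$$\mathcal E(tD_tf_t,\Phi_1)=t^{-\varepsilon}\mathcal E(f_t,g_t)\le Ct^{-\varepsilon}.$$
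Both measures on the left have $B\le q$, and hence $B_a\le Cq^{2/3}$ by Lemma 4(c). This gives the stated rate. ∎

**Remark.** In [14, 18], a profile is a nonnegative function of finite mass satisfying
$$x^2\Phi(x)=\int_0^x\int_{x-y}^\infty yK(y,z)\Phi(y)\Phi(z)\,dz\,dy.$$
Multiply by $-\partial_x(e_q(x)/x)\ge0$ and integrate. Tonelli's theorem gives $B-qB'=J$, which is (3) for $t^{-1}D_{1/t}\Phi$. So Theorem 1 also gives uniqueness of the unit-mass profile in that sense.

### Proof of Theorem 2(1)

The Laplace–Stieltjes transform of $U$ is $b'$. By Karamata's theorems and the monotone density theorem [1, §§1.5, 1.7], for $0<\rho\le1$,

$$U\text{ is regularly varying at }\infty\text{ with index }1-\rho\iff b\text{ is regularly varying at }0\text{ with index }\rho .\tag{15}$$

The solutions $\lambda D_{s(\lambda)}f_{\lambda t}$ therefore have traces
$$b(q/s(\lambda))\big/b(1/s(\lambda))\to q^\rho .$$
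Fix $\rho'\in(a,\rho)$. By Potter's bound [1, Theorem 1.5.6], these traces are at most $2q^{\rho'}$ for $q\le1$ and large $\lambda$. Corollary 11 applies. ∎

## 6. Proof of Theorem 2(2)

Put $\hat f_t=tD_{s(t)}f_t$. Write $\hat B_\alpha(t,\cdot)$ and $\hat J(t,\cdot)$ for its transforms, and put $\beta=B[\Phi]$.

*Step 1: the scale.* We have
$$\frac{M_a(f_t)}{M_0(f_t)\,s(t)^a}\to\frac{M_a(\Phi)}{M_0(\Phi)}.$$
Replacing $s$ by an asymptotically equivalent function does not affect the convergence. So we may assume that $s^a$ is a constant multiple of $M_a(f_t)/M_0(f_t)$.

Lemma 5(b) gives $\hat f_t((0,\delta])\le\exp(-\frac14M_a(\hat f_t)\delta^{-a})$. Hence the finite measures $(x^a+x^{-a})\hat f_t$ converge weakly to $(x^a+x^{-a})\Phi$. For $\alpha\in\{0,a\}$,
$$t\frac d{dt}\log M_\alpha(f_t)=\frac1{2M_\alpha(\hat f_t)}\iint K\,\Delta(x^\alpha)\,d\hat f_td\hat f_t .$$
By (9), the right side converges as $t\to\infty$. So $\nu(t):=t\frac d{dt}\log s(t)$ has a finite limit $\nu$.

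*Step 2: the exponent.* We have
$$t\partial_t\hat B=\hat B-\nu(t)\,q\hat B'-\hat J.$$
For fixed $q$ the right side converges. Since $\hat B$ is bounded, the limit must be $0$. Thus
$$1-\nu\,q\beta'/\beta=J[\Phi]/\beta.$$
By Lemma 4(a) and (b), every admissible measure with $M_{-a}<\infty$ satisfies

$$0<J/B\le2B_a\,M_{-a}/M_0.\tag{16}$$

So $J[\Phi]/\beta\to0$ as $q\to0$. Since $0\le q\beta'/\beta\le1$, it follows that $\nu\ge1$.

Put $\rho=1/\nu$. Then $q\beta'/\beta\le\rho$, and $q\beta'/\beta\to\rho$ as $q\to0$. Hence $\beta$ is regularly varying at $0$ with index $\rho$, and $\beta(q)\ge\beta(1)q^\rho$ for $q\le1$. Since $M_a(\Phi)<\infty$, formula (6) forces $\rho>a$.

*Step 3: back to the initial datum.* Fix $\rho'\in(a,\rho)$ and put $\gamma=\hat J/\hat B$, so that
$$-t\partial_t\log B(t,q)=\gamma(t,qs(t)).$$
By (16), $\gamma\le C\hat B_a$ for large $t$. The function $\hat B_a(t,\cdot)$ is increasing and converges to $B_a[\Phi]$, which vanishes at $0+$. So there are $p_0,t_0>0$ such that
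$$\nu(t)\ge\tfrac12,\qquad\frac{1-\gamma(t,p)}{\nu(t)}\ge\rho'\qquad(t\ge t_0,\ p\le p_0).$$

For fixed $q$, the variable $p=qs(t)$ increases to infinity on $[t_0,\infty)$. While $p\le p_0$, we have
$$\frac{d\log(tB(t,q))}{d\log p}\ge\rho'.$$
Follow this curve forward until $p=p_0$, and use $tB\le1/2$. This gives $\hat B(t,p)\le(p/p_0)^{\rho'}$ for $t\ge t_0$ and $p\le p_0$. For $p>p_0$ the same bound is trivial.

Lemma 4(c) now gives $\gamma(t,p)\le Cp^{\rho'-a}$. Since $dr/r\le2\,d\log s(r)$,
$$0\le\log\frac{B(t_0,q)}{B(t,q)}=\int_{t_0}^t\gamma(r,qs(r))\frac{dr}r\le C\,(qs(t))^{\rho'-a}.$$

Fix $u,p>0$, take $q=p/s(t)$, and let $t\to\infty$. Applying the last estimate at $q$ and at $uq$ gives
$$\limsup_{q\to0}\Big|\log\frac{B(t_0,uq)}{B(t_0,q)}-\log\frac{\beta(up)}{\beta(p)}\Big|\le C_u\,p^{\rho'-a}.$$
Letting $p\to0$ shows that $B(t_0,\cdot)$ is regularly varying at $0$ with index $\rho$. By Lemma 5(d), so is $b$. By (15), $U$ is regularly varying with index $1-\rho$.

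Part (1) now gives $tD_{\tilde s(t)}f_t\Rightarrow\Phi_\rho$ for some $\tilde s$. Comparing moments of order $a$ shows that $s/\tilde s$ tends to some $c\in(0,\infty)$. Hence $\Phi=D_c\Phi_\rho$. ∎

## 7. Proof of Theorem 3

For $\lambda\ge1$ put $\mu_t^\lambda=\lambda D_\lambda\mu_{\lambda t}$. This solves the same equation with $k$ replaced by $k_\lambda(z,w)=k(\lambda z,\lambda w)$. Let $f_t^\lambda$ be its image under $z\mapsto|z|$, with transforms $B^\lambda$ and $J^\lambda$. Put $b=B^1(0,\cdot)$.

*Step 1: uniform bounds.* Testing with $e_q(|z|)$ gives

$$-\partial_tB^\lambda=J^\lambda+R^\lambda,\qquad R^\lambda=\frac12\iint(k_\lambda-1)K(|z|,|w|)\,e_q(|z|)e_q(|w|)\,d\mu_t^\lambda d\mu_t^\lambda,\tag{17}$$

where $k_0J^\lambda\le J^\lambda+R^\lambda\le J^\lambda/k_0$. As in Lemma 5(a),
$$B^\lambda\le\min\big(q,1/(2k_0t)\big)\le C(q/t)^{1/2}.$$
Lemma 4(c) therefore gives

$$J^\lambda+|R^\lambda|\le Cq^{3/2}t^{-1/2}\qquad(q,t>0).\tag{18}$$

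The proof of Lemma 5(b) gives

$$f_1^\lambda((0,\delta])\le k_0^{-1}\exp\big(-\tfrac14k_0M_a(f_1^\lambda)\delta^{-a}\big).\tag{19}$$

For $\varphi=e_q(z_i)$ we have $|\Delta\varphi|\le e_q(|z|)e_q(|w|)$. So, by (18), $\int e_q(z_i)\,d\mu_t^\lambda$ differs from its initial value by $O(q^{3/2}t^{1/2})$. Dividing by $q$ and letting $q\to0$ shows that $\int z\,d\mu_t^\lambda=\omega$ for all $t$.

The probability measures $P^\lambda=|z|\mu_1^\lambda$ are tight on $E$. Indeed, $P^\lambda(|z|<\delta)\le\delta/(2k_0)$. Also, by (18) and concavity of $b$,
$$P^\lambda(|z|>2/q)\le2\big(1-B^\lambda(1,q)/q\big)\le2\big(1-b(q)/q\big)+Cq^{1/2},$$
which tends to $0$ with $q$.

*Step 2: localization.* Put $u(z)=z/|z|$ and $V(z)=|z|\,\|u(z)-\omega\|^2$, with the Euclidean norm. Then
$$-\Delta V(z,w)=\frac{|z||w|}{|z|+|w|}\,\|u(z)-u(w)\|^2\ge0 .$$
The functions $\min(V,n)$ are bounded and subadditive. Testing with them shows that $W(t)=\int V\,d\mu_t$ is nonincreasing. By Fatou's lemma and $\mathcal K\ge4k_0$, it also shows that
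$$Y(t)=\iint|\Delta V|\,d\mu_td\mu_t$$
is integrable on $(0,\infty)$.

Choose $\lambda_n\to\infty$ such that $\lambda_nY(\lambda_n)\to0$ and $P^{\lambda_n}$ converges weakly to some $P$. We have
$$\lambda Y(\lambda)=\iint\frac{\|u(z)-u(w)\|^2}{|z|+|w|}\,dP^\lambda dP^\lambda.$$
So $u$ is $P$-almost surely constant. The constant is $\int u\,dP=\omega$. Hence $W(\lambda_n)=\int\|u-\omega\|^2dP^{\lambda_n}\to0$. By monotonicity, $W(t)\to0$ as $t\to\infty$.

*Step 3: the error in (17) vanishes.* Fix $t,q>0$ and put $\psi(z)=(|z|^a+|z|^{-a})e_q(|z|)$. By (9),
$$|R^\lambda|\le\iint|k_\lambda-1|\,\psi(z)\psi(w)\,d\mu_t^\lambda d\mu_t^\lambda .$$
Let $E_{\delta,\eta}=\{\delta\le|z|\le1/\delta,\ \|u(z)-\omega\|\le\eta\}$. The bounds on number and mass show that $\int\psi\,d\mu_t^\lambda\le C$ and
$$\int_{E\setminus E_{\delta,\eta}}\psi\,d\mu_t^\lambda\le C\delta^{2/3}+C_\delta\,\eta^{-2}W(\lambda t).$$
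By the hypothesis on $k$ and compactness,
$$\lim_{\eta\to0}\ \limsup_{\lambda\to\infty}\ \sup_{E_{\delta,\eta}\times E_{\delta,\eta}}|k_\lambda-1|=0.$$
Letting $\lambda\to\infty$, then $\eta\to0$, then $\delta\to0$ gives $R^\lambda(t,q)\to0$.

*Step 4: the limit.* We repeat the compactness argument of Lemma 7, using (18) for equicontinuity and domination. Every sequence $\lambda\to\infty$ has a subsequence along which, for all $t>0$, the measures $f_t^\lambda$ converge vaguely, together with $M_a$ and the three transforms.

By Step 3 the limit satisfies (3). Its trace is $\lim\lambda b(q/\lambda)=q$. It is nonzero at every time, because $B\ge q-Cq^{3/2}t^{1/2}$. By Proposition 10 it is $t^{-1}D_{1/t}\Phi_1$. Thus $f_1^\lambda\to\Phi_1$ vaguely and $M_a(f_1^\lambda)\to M_a(\Phi_1)>0$.

By (19) and the tightness of $P^\lambda$, the measures $(1+|z|)\mu_1^\lambda$ are bounded and tight on $E$ as $\lambda\to\infty$. By Step 2, every limit point of $\mu_1^\lambda$ is carried by the ray through $\omega$. Its size distribution is $\Phi_1$, so it is the image of $\Phi_1$ under $x\mapsto x\omega$. This proves the theorem. ∎
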